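\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BS}{{\mathbb S}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\rd}{{\rm d}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Hess}{{\rm Hess}}

\title[Nonsingular dual varieties and Legendrian submanifolds]{The classification of
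nonsingular dual varieties and equisingular Legendrian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Zak, the dual of a nonsingular linearly nondegenerate variety
$Z \subsetneq \BP^N$ has dimension at least $\dim Z$. Ein classified the cases of equality
under the assumption $\dim Z \leq 2N/3$, which Hartshorne's conjecture would make superfluous.
We remove this assumption. In particular, the nonlinear nonsingular varieties with nonsingular
duals are the quadrics, $\BP^1 \times \BP^{n-1}$, $\Gr(2,5)$ and the spinor tenfold.
This classifies the Legendrian submanifolds that arise from conormal varieties. The same method
shows that a nonlinear Legendrian submanifold whose osculating hyperplane sections are
equisingular is a subadjoint variety.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

All varieties are complex and irreducible. A projective manifold is a nonsingular projective
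variety of positive dimension. We write $\BP V$ for the space of lines in a vector space $V$,
and call a subvariety of $\BP V$ linearly nondegenerate if it spans $\BP V$. Homology and
cohomology have rational coefficients. The paper is built on the following notion.

\begin{definition}\label{d.equi}
Let $Z \subset \BP V$ and $Y \subset \BP V^{\vee}$ be projective manifolds. For $y \in Y$, let
$y^{\perp} \subset \BP V$ be the corresponding hyperplane. Assume that
$Z \not\subset y^{\perp}$ for some $y \in Y$.
\begin{itemize}
\item[(i)] The {\em incidence divisor} of $(Z,Y)$ is
$$\sH := \{ (z,y) \in Z \times Y \mid z \in y^{\perp} \}.$$
\item[(ii)] We say that $\sH$ is {\em equisingular over $Y$} (resp. {\em over $Z$}) if it has a
complex analytic Whitney stratification each of whose strata is mapped submersively to $Y$
(resp. to $Z$).
\item[(iii)] The pair $(Z,Y)$ is {\em equisingular} if $\sH$ is equisingular over both $Y$ and
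$Z$.
\end{itemize}
\end{definition}

\bigskip
In \cite{HL}, Hwang and Li identified nondegenerate lines on holomorphic contact manifolds of
dimension $2m+3$ with a class of distributions of small growth vector $(2m,3m,3m+2)$. The
link between the two is the variety of minimal rational tangents (VMRT) of the lines. It is a
Legendrian submanifold of $\BP^{2m+1}$, and its third fundamental form is the cubic form that
defines the symbol algebra of the distribution. Their motivation was the LeBrun--Salamon
conjecture, which has since been proved (see \cite{Op}, \cite{HLW} and the account \cite{Fu}).
Thus the only nonlinear connected VMRT's of lines on Fano contact manifolds are the homogeneous
ones, the {\em subadjoint varieties}. On noncompact contact manifolds, by contrast, arbitrary
Legendrian submanifolds occur as VMRT's (see \cite{Hw22}). What remains is to understand the
projective Legendrian submanifolds themselves: which ones exist, and how to recognize the
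homogeneous ones. We settle one problem of each kind.

The basic construction of Legendrian varieties uses conormal varieties (see \cite{LM} and
\cite{Bu08}). It gives a one-to-one correspondence
\begin{equation*}
\left\{ \begin{array}{c} \mbox{nonlinear Legendrian} \\
\mbox{manifolds in } \BP(V \oplus V^{\vee}) \\
\mbox{stable under } (tv, t^{-1}\eta) \end{array} \right\}
\stackrel{(\textsf{Conormal})}{\Longleftrightarrow}
\left\{ \begin{array}{c} \mbox{nonlinear projective} \\
\mbox{manifolds } Z \subset \BP V \mbox{ with} \\
\mbox{nonsingular dual } Z^{\vee} \end{array} \right\}.
\end{equation*}
To determine the right hand side is a classical problem of projective geometry. Let
$Z \subsetneq \BP^N$ be a linearly nondegenerate projective manifold of dimension $n$. Zak's
theorem on tangencies gives $\dim Z^{\vee} \geq n$, and so equality holds when $Z^{\vee}$ is
nonsingular. In Theorem 4.5 of \cite{Ei}, Ein classified the cases of equality {\em under the
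assumption $n \leq 2N/3$}. Since a nonsingular linearly nondegenerate complete intersection has
a hypersurface as its dual, Hartshorne's conjecture \cite{Ha} predicts that there are no further
cases. This is known when $Z$ is cut out by quadrics, by the work of Ionescu and Russo
\cite{IR}. To our knowledge, the general case has remained open (see \cite{Te} for a survey).

Our main result, Theorem \ref{t.dual}, gives the classification with no assumption on the
codimension:
\begin{equation*}
\dim Z^{\vee} = \dim Z \ \ \Longleftrightarrow \ \ Z \mbox{ is }
\left\{ \begin{array}{l} \mbox{a hypersurface, or} \\
\mbox{the Segre variety } \BP^1 \times \BP^{n-1} \subset \BP^{2n-1}, \mbox{ or} \\
\mbox{the Grassmannian } \Gr(2,5) \subset \BP^9, \mbox{ or} \\
\mbox{the spinor variety } \BS_5 \subset \BP^{15}. \end{array} \right.
\end{equation*}
The dual $Z^{\vee}$ is nonsingular exactly for the quadrics and the last three cases. This also
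determines the left hand side of (\textsf{Conormal}), see Corollary \ref{c.conormal}. The proof
uses neither Hartshorne's conjecture nor Ein's classification.

Our second result, Theorem \ref{t.Legendrian}, concerns an arbitrary nonlinear projective
Legendrian submanifold $S$. The symplectic form attaches to each $s \in S$ a hyperplane
$s^{\perp}$, which osculates $S$ at $s$. The equation of $S \cap s^{\perp}$ at $s$ begins with
the cubic form used in \cite{HL}. We prove that $S$ is a subadjoint variety if and only if these
hyperplane sections form an equisingular family. Other characterizations of subadjoint varieties
are known, by quadratic equations \cite{Bu06} and by contact prolongations \cite{Hw20}; see also
\cite{Cod} for the codegree. Ours involves only the singularities of these sections.

Both results come from a general theorem on equisingular pairs, modeled on the next example.

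\begin{example}\label{e.flag}
Let $V$ be a nontrivial irreducible representation of a semisimple group $G$, and let
$Z \subset \BP V$ and $Y \subset \BP V^{\vee}$ be the closed orbits. There are finitely many
$G$-orbits on $Z \times Y$. They form a Whitney stratification, and each of them is mapped
submersively to both factors. So the pair $(Z,Y)$ is equisingular. For each $y \in Y$, the
complement $Z \setminus y^{\perp}$ is an open Bruhat cell, hence an affine space.
\end{example}

Theorem \ref{t.affine} says that the last property holds for {\em every} equisingular pair:
a linear projection identifies $Z \setminus y^{\perp}$ with an affine space.

Here is an outline of the argument. The complement $\sU$ of $\sH$ in $Z \times Y$ is an affine
variety that fibers over both compact factors. In Section \ref{s.polar}, we deduce that the
fibers are acyclic, and that $\sU$ is finite over twisted cotangent bundles of $Y$ and of $Z$.
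Playing the cohomological dimension of an affine variety against a fibration is an idea of
Sommese \cite{So}. In Section \ref{s.affine}, we compute the self-intersection number of the
generator of the middle homology of $\sU$ in three ways. This forces both finite maps to have
degree one, and is the key step. Sections \ref{s.dual} and \ref{s.Legendrian} bound the degree of
the inverse of the linear projection by two and three, respectively. Translations of the affine
space then extend to projective automorphisms, as for the Euler-symmetric varieties of
\cite{FH}, and $Z$ is homogeneous.

\section{Incidence divisors and polar maps}\label{s.polar}

\begin{notation}\label{n.basic}
For a projective manifold $Z \subset \BP V$ and $z \in Z$, we denote by
$\widehat{z} \subset \widehat{Z} \subset V$ the affine cones and by $\widehat{T}_z Z \subset V$
the affine tangent space. In Definition \ref{d.equi}, put
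$$\sU := (Z \times Y) \setminus \sH, \qquad Z_y := Z \setminus y^{\perp},$$
and let $Z \stackrel{p}{\leftarrow} \sU \stackrel{q}{\rightarrow} Y$ be the projections. Since
$\sH$ is a hyperplane section under the Segre embedding, $\sU$ is a nonsingular affine variety.
Given local holomorphic lifts $v(z) \in \widehat{z} \setminus \{0\}$ and
$\eta(y) \in \widehat{y} \setminus \{0\}$, the function
$$h(z,y) := \langle v(z), \eta(y) \rangle$$
is a local equation of $\sH$. We write $\rd h = \rd_Z h + \rd_Y h$ for the decomposition of its
differential along the two factors.
\end{notation}

\begin{definition}\label{d.polar}
In Notation \ref{n.basic}, let $M_y$ be the set of linear maps
$\widehat{T}_y Y \to \widehat{y}$ that restrict to the identity on $\widehat{y}$.
\begin{itemize}
\item[(i)] The set $M_y$ is an affine space modeled on
${\rm Hom}(\widehat{T}_y Y/\widehat{y}, \widehat{y}) = T^{\vee}_y Y$. As $y$ varies, we obtain
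an affine bundle $M \to Y$ modeled on $T^{\vee} Y$. This is the twisted cotangent bundle of
$\sO_Y(1)$, called the canonical extension in \cite{GW}.
\item[(ii)] The {\em polar map} $\Psi: \sU \to M$ is the morphism over $Y$ that sends $(z,y)$ to
the projection of $\widehat{T}_y Y$ onto $\widehat{y}$ along the hyperplane annihilated by
$\widehat{z}$. We denote its restriction over $y$ by $\Psi_y: Z_y \to M_y$.
\item[(iii)] Exchanging the roles of $Z$ and $Y$, we obtain an affine bundle $M' \to Z$ and a
polar map $\Psi': \sU \to M'$.
\end{itemize}
\end{definition}

A nonzero vector $\eta \in \widehat{y}$ gives identifications
\begin{equation}\label{e.chart}
Z_y = \{ v \in \widehat{Z} \mid \langle v, \eta \rangle = 1 \}, \qquad
M_y = \{ a \in (\widehat{T}_y Y)^{\vee} \mid a(\eta) = 1 \},
\end{equation}
under which $\Psi_y(v)$ is the restriction of $v$ to $\widehat{T}_y Y$. So $\Psi_y$ is the linear
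projection with center $\BP (\widehat{T}_y Y)^{\perp}$. In the local trivialization of $M$
defined by a lift $\eta(y)$, the map $\Psi$ is given by $\rd_Y h/h$.

We recall two standard facts. Part (i) is Thom's first isotopy lemma (see Part I, Section 1.5 of
\cite{GM}). The first half of (ii) follows from the \L ojasiewicz inequality
$\| \rd h \| \geq C |h|^{\theta}$ with $C>0$ and $\theta < 1$. The second half is the theorem of
\cite{BMM} and \cite{Pa} that a Whitney stratification of the zero set of a holomorphic function
satisfies Thom's condition for that function.

\begin{proposition}\label{p.Thom}
In Notation \ref{n.basic}, fix a complex analytic Whitney stratification of $\sH$.
\begin{itemize}
\item[(i)] If every stratum is mapped submersively to $Y$, then $q: \sU \to Y$ is a
topologically locally trivial fibration.
\item[(ii)] Let $x_i \in \sU$ converge to $x \in \sH$. Then $\rd h(x_i) \neq 0$ for large $i$ and
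$|h(x_i)|/\| \rd h(x_i) \| \to 0$. Moreover, every limit of the covectors
$\rd h(x_i)/\| \rd h(x_i) \|$ annihilates the tangent space at $x$ of the stratum containing $x$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{p.finite}
In Definition \ref{d.polar}, if $\sH$ is equisingular over $Z$, then $\Psi$ is a finite morphism.
\end{proposition}

\begin{proof}
As $\sU$ is affine, it is enough to show that $\Psi$ is proper. Otherwise, there is a sequence
$x_i \in \sU$ converging to a point $x = (z,y) \in \sH$ such that $\Psi(x_i)$ converges in $M$.
Then $\| \rd_Y h(x_i) \| / |h(x_i)|$ is bounded. By Proposition \ref{p.Thom} (ii),
$$\| \rd_Y h(x_i) \| / \| \rd h(x_i) \| \to 0 .$$
Thus a subsequence of $\rd h(x_i)/\| \rd h(x_i) \|$ converges to a nonzero covector pulled back
from $T_z^{\vee} Z$. This covector annihilates the tangent space of the stratum through $x$.
That is impossible, because this tangent space surjects onto $T_z Z$.
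\end{proof}

\begin{proposition}\label{p.acyclic}
In Notation \ref{n.basic}, assume that $(Z,Y)$ is equisingular. Then $\dim Z = \dim Y$, and
$$p^*: H^*(Z) \to H^*(\sU), \qquad q^*: H^*(Y) \to H^*(\sU)$$
are isomorphisms.
\end{proposition}

\begin{proof}
Write $n = \dim Z$ and $n' = \dim Y$. By Proposition \ref{p.Thom} (i), the map $q$ is a locally
trivial fibration. Its fibers $Z_y$ are nonempty and connected. Let $d$ be the largest integer
with $H^d(Z_y) \neq 0$, and let $\sR$ be the local system on $Y$ with fibers $H^d(Z_y)$. In the
Leray spectral sequence of $q$ with coefficients in $q^* \sR^{\vee}$, the terms $E_2^{i,j}$ vanish
for $i > 2n'$ and for $j > d$. Hence
$$H^{2n'+d}(\sU, q^* \sR^{\vee}) = H^{2n'}(Y, \sR \otimes \sR^{\vee}).$$
The right hand side is Poincar\'e dual to $H^0(Y, {\rm End}(\sR))$, so it is nonzero. On the other
hand, the nonsingular affine variety $\sU$ has the homotopy type of a CW complex of dimension at
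most $n+n'$, by \cite{AF}. It follows that $n' + d \leq n$.

The same argument for $p$ gives $n + d' \leq n'$, where $d'$ is the top degree of the cohomology
of its fibers. So $n = n'$ and $d = d' = 0$. The fibers of $p$ and $q$ thus have the cohomology of
a point, which proves the proposition.
\end{proof}

\section{From equisingular pairs to affine spaces}\label{s.affine}

We can now state the general theorem announced after Example \ref{e.flag}.

\begin{theorem}\label{t.affine}
Let $Z \subset \BP V$ and $Y \subset \BP V^{\vee}$ be an equisingular pair of projective
manifolds. Then the polar map $\Psi: \sU \to M$ is an isomorphism. In particular, for every
$y \in Y$, the linear projection $\Psi_y$ is an isomorphism from $Z \setminus y^{\perp}$ onto the
affine space $M_y$.
\end{theorem}

\begin{notation}\label{n.c}
In Theorem \ref{t.affine}, Proposition \ref{p.acyclic} shows that $Z$ and $Y$ have the same
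dimension $n$ and the same Euler characteristic $\chi$, and that $H_{2n}(\sU)$ is
one-dimensional. Define $c \in H_{2n}(\sU)$ and a nonzero rational number $\epsilon$ by
$$q_* c = [Y], \qquad p_* c = \epsilon [Z].$$
Let $c \cdot c$ be the self-intersection number of $c$ in the oriented $4n$-dimensional real
manifold $\sU$. By Proposition \ref{p.finite} and its symmetric version, $\Psi$ and $\Psi'$ are
finite morphisms between varieties of dimension $2n$. Let $\delta$ and $\delta'$ be their
degrees, which are positive integers.
\end{notation}

The proof rests on two lemmata, which compute $c \cdot c$ in $Z \times Y$ and in the twisted
cotangent bundles.

\begin{lemma}\label{l.graph}
In Notation \ref{n.c}, we have $c \cdot c = \epsilon \chi$, and this number is nonzero.
\end{lemma}

\begin{proof}
Let $g := (q^*)^{-1} \circ p^*: H^*(Z) \to H^*(Y)$. It is an isomorphism of graded rings. It is
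also an isomorphism of Hodge structures, because $p^*$ and $q^*$ are bijective morphisms of mixed
Hodge structures. For $\alpha \in H^{2n}(Z)$, we have
$\int_Y g(\alpha) = \langle p^* \alpha, c \rangle = \epsilon \int_Z \alpha$. So the ring
isomorphism
$$\widetilde{g} := g \otimes {\rm id}: H^*(Z \times Y) \to H^*(Y \times Y)$$
multiplies the integrals of classes of top degree by $\epsilon$.

Let $\gamma \in H^{2n}(Z \times Y)$ be Poincar\'e dual to the image of $c$. Let
$\Delta: Y \to Y \times Y$ be the diagonal and $[\Delta] \in H^{2n}(Y \times Y)$ its class. By the
K\"unneth formula, every $u \in H^{2n}(Z \times Y)$ satisfies
$u|_{\sU} = q^* \Delta^* \widetilde{g}(u)$. Thus
$$\int_{Z \times Y} \gamma \cup u = \langle u|_{\sU}, c \rangle
= \int_{Y \times Y} [\Delta] \cup \widetilde{g}(u)
= \epsilon \int_{Z \times Y} \widetilde{g}^{-1}[\Delta] \cup u .$$
It follows that $\gamma = \epsilon \, \widetilde{g}^{-1}[\Delta]$. As $\sU$ is open in
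$Z \times Y$, we obtain
$$c \cdot c = \int_{Z \times Y} \gamma^2 = \epsilon \int_{Y \times Y} [\Delta]^2
= \epsilon \chi .$$

The formula for $\gamma$ shows that it is a nonzero rational class of Hodge type $(n,n)$. The
ample class $c_1(\sO(1,1))$ restricts to zero on $\sU$, and $\gamma$ comes from $H^{2n}_c(\sU)$.
So their product vanishes, that is, $\gamma$ is primitive. By the Hodge--Riemann relations on the
$2n$-dimensional projective manifold $Z \times Y$, we have $\int \gamma^2 \neq 0$.
\end{proof}

\begin{lemma}\label{l.degree}
In Notation \ref{n.c}, we have
$$\delta \, (c \cdot c) = (-1)^n \chi \quad \mbox{ and } \quad
\delta' \, \epsilon^{-2} (c \cdot c) = (-1)^n \chi .$$
\end{lemma}

\begin{proof}
The affine bundle $M \to Y$ has a $C^{\infty}$ section. The class $b \in H_{2n}(M)$ of this
section generates $H_{2n}(M)$. Its normal bundle is $T^{\vee} Y$, so $b \cdot b = (-1)^n \chi$.
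Since $\Psi$ is a map over $Y$, we have $\Psi_* c = b$.

As $\Psi$ is proper, it induces a pull-back on cohomology with compact supports. By Poincar\'e
duality, this is a map $\Psi^!: H_{2n}(M) \to H_{2n}(\sU)$, and it satisfies
$$\Psi_* \Psi^! b = \delta \, b, \qquad (\Psi^! b) \cdot (\Psi^! b) = \delta \, (b \cdot b).$$
Because $H_{2n}(\sU)$ is spanned by $c$, the first equation gives $\Psi^! b = \delta c$. The second
then gives $\delta \, (c \cdot c) = b \cdot b = (-1)^n \chi$.

The other equality follows in the same way from $\Psi'$ and the class $\epsilon^{-1} c$, which
$p_*$ sends to $[Z]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.affine}]
By Lemma \ref{l.graph}, we have $\chi \neq 0$. Substituting $c \cdot c = \epsilon \chi$ in Lemma
\ref{l.degree}, we find
$$\delta \epsilon = (-1)^n = \delta' \epsilon^{-1}.$$
So $\delta \delta' = 1$, and hence $\delta = 1$. A finite birational morphism onto the nonsingular
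variety $M$ is an isomorphism.
\end{proof}

To pass from affine spaces to homogeneity, we look at the inverse of $\Psi_y$.

\begin{definition}\label{d.P}
In Theorem \ref{t.affine}, assume that $Z$ is linearly nondegenerate. By (\ref{e.chart}), the
inverse of $\Psi_y$ is a polynomial map $\Phi_y: M_y \to V$. Define
$$P_y := \{ \lambda \circ \Phi_y \mid \lambda \in V^{\vee} \} \subset \C[M_y].$$
This space of polynomials is isomorphic to $V^{\vee}$. It contains all polynomials of degree at
most one, which come from $\widehat{T}_y Y \subset V^{\vee}$.
\end{definition}

\begin{proposition}\label{p.homogeneous}
In Definition \ref{d.P}, suppose that the points $y \in Y$ for which $P_y$ is stable under the
translations of $M_y$ span $\BP V^{\vee}$. Then $V$ is an irreducible representation of a
semisimple group, and $Z$ is the closed orbit in $\BP V$.
\end{proposition}

\begin{proof}
Let $G \subset {\rm PGL}(V)$ be the identity component of the stabilizer of $Z$. If $P_y$ is
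stable under translations, then the translation group acts linearly on $V = P_y^{\vee}$. The map
$\Phi_y$ sends a point to the evaluation at that point, so it is equivariant. Thus the
translations preserve $Z$, and $Z_y$ lies in a single $G$-orbit. By the assumption, these open
sets $Z_y$ cover $Z$, and any two of them meet. So $G$ is transitive on $Z$.

The radical of $G$ has a fixed point on $Z$. Being normal, it fixes $Z$ pointwise. It is therefore
trivial, as $Z$ is irreducible and linearly nondegenerate. So $G$ is semisimple. For its simply
connected cover, $V^{\vee}$ is a nonzero subrepresentation of $H^0(Z, \sO(1))$, and the latter is
irreducible by the Borel--Weil theorem.
\end{proof}

\section{From small dual varieties to homogeneous spaces}\label{s.dual}

\begin{definition}\label{d.dual}
Let $Z \subsetneq \BP V = \BP^N$ be a linearly nondegenerate projective manifold of dimension $n$.
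\begin{itemize}
\item[(i)] The {\em conormal variety} of $Z$ is
$$I := \{ (z,y) \in Z \times \BP V^{\vee} \mid \BP \widehat{T}_z Z \subset y^{\perp} \}.$$
It is a projective bundle over $Z$, of dimension $N-1$. As a scheme, it is defined in
$Z \times \BP V^{\vee}$ by the equations $h = \rd_Z h = 0$.
\item[(ii)] The {\em dual variety} $Z^{\vee}$ is the image of $I$ in $\BP V^{\vee}$. The
{\em defect} of $Z$ is ${\rm def}(Z) := N - 1 - \dim Z^{\vee}$.
\end{itemize}
\end{definition}

We use the biduality theorem (see \cite{Te}) without further mention. It says that $I$ is also the
closure of the projectivized conormal bundle of the nonsingular locus of $Z^{\vee}$. In
particular, the general fiber of $I \to Z^{\vee}$ is a linear subspace of dimension
${\rm def}(Z)$. Note also that $Z^{\vee}$ is linearly nondegenerate. Otherwise, all the tangent
spaces of $Z$ would contain a fixed point and $Z$ would be a cone, whereas a nonsingular cone is
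linear.

The next proposition collects the other known results that we need. Part (i) is Zak's theorem on
tangencies \cite{Za}, (ii) is Lemma 2.12 of \cite{Fj}, (iii) is from \cite{FuH}, and (iv) is the
classification of \cite{KM} (see also \cite{Sn}).

\begin{proposition}\label{p.known}
\begin{itemize}
\item[(i)] In Definition \ref{d.dual}, every fiber of $I \to Z^{\vee}$ has dimension at most
$N-1-n$.
\item[(ii)] Let $f$ be a surjective morphism from a projective manifold with an ample line bundle
$L$ onto a normal variety $B$. Suppose that all fibers of $f$ have pure dimension $k$ and that the
general fiber, polarized by $L$, is $(\BP^k, \sO(1))$. Then $B$ is nonsingular and $f$ is a
$\BP^k$-bundle with $L$ of degree one on the fibers.
\item[(iii)] A finite unramified morphism from a projective variety of dimension $n$ to $\BP^N$ is
an embedding if $2n > N$.
\item[(iv)] Let $Z \subsetneq \BP V$ be the closed orbit in an irreducible representation of a
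semisimple group, with ${\rm def}(Z) > 0$. Then $Z$ is one of the following.
\begin{itemize}
\item[(a)] The Grassmannian $\Gr(2,2r+1)$, $r \geq 2$, in its Pl\"ucker embedding, of defect $2$.
\item[(b)] The spinor variety $\BS_5 \subset \BP^{15}$, of dimension $10$ and defect $4$.
\item[(c)] A Segre product $Z_1 \times Z_2$ with $\dim Z_2 > 0$, of defect
${\rm def}(Z_1) - \dim Z_2$. Here $Z_1$ is as in {\rm (a)} or {\rm (b)}, or $Z_1 = \BP^r$ with the
convention ${\rm def}(\BP^r) = r$.
\end{itemize}
\end{itemize}
\end{proposition}

Here is the classification displayed in Section \ref{s.intro}.

\begin{theorem}\label{t.dual}
Let $Z \subsetneq \BP^N$ be a linearly nondegenerate projective manifold of dimension $n$. Then
$\dim Z^{\vee} = n$ if and only if $Z$ is projectively equivalent to one of the following:
\begin{itemize}
\item[(i)] a hypersurface;
\item[(ii)] the Segre variety $\BP^1 \times \BP^{n-1} \subset \BP^{2n-1}$ with $n \geq 3$;
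\item[(iii)] the Grassmannian $\Gr(2,5) \subset \BP^9$;
\item[(iv)] the spinor variety $\BS_5 \subset \BP^{15}$.
\end{itemize}
The dual variety $Z^{\vee}$ is nonsingular if and only if $Z$ is a quadric hypersurface or one of
the varieties {\rm (ii)--(iv)}.
\end{theorem}

Two lemmata reduce the theorem to Section \ref{s.affine}. The first uses the self-duality of the
normal bundle of a contact locus, which is due to Ein \cite{Ei}.

\begin{lemma}\label{l.smooth}
In Definition \ref{d.dual}, if $\dim Z^{\vee} = n \leq N-2$, then $Z^{\vee}$ is nonsingular.
\end{lemma}

\begin{proof}
Put $k := {\rm def}(Z) = N-1-n \geq 1$. By Proposition \ref{p.known} (i), all fibers of
$I \to Z^{\vee}$ have pure dimension $k$. Let
$$I \stackrel{f}{\longrightarrow} B \stackrel{\nu}{\longrightarrow} \BP V^{\vee}$$
be the Stein factorization. By Proposition \ref{p.known} (ii) with $L = \sO(1,1)|_I$, the variety
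$B$ is nonsingular and $f$ is a $\BP^k$-bundle. Each fiber of $f$ is embedded in $Z$ as a linear
subspace.

Fix $b \in B$, and put $y = \nu(b)$ and $\Lambda = f^{-1}(b) \subset Z$. Let $\sN$ be the normal
bundle of $\Lambda$ in $Z$, of rank $n-k$. The hyperplane $y^{\perp}$ is defined by a section of
$\sO_Z(1)$ whose first jet vanishes along $\Lambda$. Its Hessian annihilates $T\Lambda$ and so
defines a symmetric homomorphism
$$\alpha: \sN \to \sN^{\vee} \otimes \sO_{\Lambda}(1).$$
Since $I$ is defined by $h = \rd_Z h = 0$, the kernel of the Hessian at $z \in \Lambda$ is
$$T_{(z,y)} I \cap (T_z Z \oplus 0) = {\rm Ker}(\rd \nu \circ \rd_{(z,y)} f).$$
Dividing by $T_z \Lambda = {\rm Ker}(\rd_{(z,y)} f)$, we see that $\alpha$ has constant rank, with
$${\rm Ker}(\alpha) \cong {\rm Ker}(\rd_b \nu) \otimes \sO_{\Lambda} \cong
\sO_{\Lambda}^{\oplus j}, \qquad j := \dim {\rm Ker}(\rd_b \nu).$$
By the symmetry of $\alpha$, its cokernel is $\sO_{\Lambda}(1)^{\oplus j}$. Taking degrees on a
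line in $\Lambda$, we obtain
$$j = \deg (\sN^{\vee}(1)) - \deg \sN = n - k - 2 \deg \sN .$$
The right hand side does not depend on $b$, and $j=0$ for general $b$. So $j = 0$ for all $b$, that
is, $\nu$ is unramified.

The same equation shows that $n-k$ is even. It is positive, since $Z$ is not linear. Hence
$N = n+k+1 \leq 2n-1$, and $\nu$ is an embedding by Proposition \ref{p.known} (iii).
\end{proof}

\begin{lemma}\label{l.Morse}
In Definition \ref{d.dual}, assume that $Y := Z^{\vee}$ is nonsingular. Then
\begin{itemize}
\item[(i)] the pair $(Z,Y)$ is equisingular; and
\item[(ii)] for every $y \in Y$, the polynomials in $P_y$ have degree at most two.
\end{itemize}
\end{lemma}

\begin{proof}
The variety $I$ is the projectivized conormal bundle of both $Z$ and $Y$. Hence it is mapped
submersively to both. Its ideal sheaf $\sI$ in $Z \times Y$ is locally generated by $h$ and the
components of $\rd_Z h$, and also by $h$ and the components of $\rd_Y h$. In particular, $h$ and
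$\rd h$ vanish along the submanifold $I$, so
\begin{equation}\label{e.square}
h \in \sI^2 .
\end{equation}
By Nakayama's lemma, the components of $\rd h$ generate $\sI$ near $I$. This means that the Hessian
of $h$ is nondegenerate on the normal bundle of $I$. By the holomorphic Morse lemma with
parameters, near each point of $I$ there are local coordinates on $Z \times Y$ in which
$$I = \{ w_1 = \cdots = w_r = 0 \}, \qquad h = w_1^2 + \cdots + w_r^2 .$$
At the points of $\sH \setminus I$, both $\rd_Z h$ and $\rd_Y h$ are nonzero. So
$\sH \setminus I$ is nonsingular and is mapped submersively to both factors. The normal form shows
that $\{ I, \sH \setminus I \}$ is a Whitney stratification. This proves (i).

To prove (ii), fix $y \in Y$, a nonzero vector $\eta \in \widehat{y}$ and a Hermitian norm on $V$.
For $v \in \widehat{Z}$, let $\bar{v}$ be the restriction of $v$ to $\widehat{T}_y Y$. The
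components of $\bar{v}$ are $h$ and the components of $\rd_Y h$, which generate $\sI$. By
(\ref{e.square}) and the compactness of $Z$, there is a constant $C$ such that
$|\langle v, \eta \rangle| \leq C \| \bar{v} \|^2$ for all unit vectors $v \in \widehat{Z}$. By
homogeneity,
$$|\langle v, \eta \rangle| \, \| v \| \leq C \| \bar{v} \|^2 \quad
\mbox{ for all } v \in \widehat{Z}.$$
Taking $v = \Phi_y(a)$, we get $\| \Phi_y(a) \| \leq C \| a \|^2$ for all $a \in M_y$. So the
polynomial map $\Phi_y$ has degree at most two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.dual}]
It is classical that the dual of a nonlinear nonsingular hypersurface is a hypersurface, and that
quadrics and the varieties (ii)--(iv) are projectively equivalent to their duals (see \cite{Ei} or
\cite{Te}). We prove the converse statements.

Suppose first that $Z^{\vee}$ is nonsingular. By Lemma \ref{l.Morse} (i) and Proposition
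\ref{p.acyclic}, we have $\dim Z^{\vee} = n$. For each $y \in Z^{\vee}$, the space $P_y$ contains
the polynomials of degree at most one. By Lemma \ref{l.Morse} (ii), it consists of polynomials of
degree at most two. Any such space is stable under translations. As $Z^{\vee}$ is linearly
nondegenerate, Proposition \ref{p.homogeneous} shows that $Z$ is the closed orbit in an irreducible
representation of a semisimple group. Its defect is $N-1-n$.

If $N-1-n = 0$, then $Z$ and $Z^{\vee}$ are nonsingular hypersurfaces, say of degrees $e$ and $e'$.
Their Gauss maps are inverse to each other and are given by forms of degrees $e-1$ and $e'-1$
without common zeros. So $(e-1)(e'-1) = 1$, and $Z$ is a quadric.

If $N-1-n > 0$, we go through the list in Proposition \ref{p.known} (iv). In case (a), we have
$N-1-n = 2r^2-3r$, which equals $2$ only for $r=2$. This gives (iii), and case (b) gives (iv). In
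case (c), let $Z_i$ span $\BP^{N_i}$. The equality ${\rm def}(Z) = N-1-n$ reads
$$(N_1+1)(N_2+1) = \dim Z_1 + {\rm def}(Z_1) + 2 .$$
The left hand side is at least $2N_1+2$. The right hand side is at most $2N_1+2$, with equality
only for $Z_1 = \BP^{N_1}$. Thus $Z_1 = \BP^{N_1}$ and $Z_2 = \BP^1$, which gives (ii).

Finally, suppose only that $\dim Z^{\vee} = n$ and that $Z$ is not a hypersurface. Then $Z^{\vee}$
is nonsingular by Lemma \ref{l.smooth}. So $Z$ is one of the varieties (ii)--(iv).
\end{proof}

We translate the theorem through (\textsf{Conormal}). Let $(W, \omega)$ be a symplectic vector
space. A projective manifold $S \subset \BP W$ is {\em Legendrian} if $\widehat{T}_s S$ is a
Lagrangian subspace for every $s \in S$. A nonlinear Legendrian manifold is linearly nondegenerate.
Indeed, if $\omega(w, \widehat{S}) = 0$ for some $w \neq 0$, then $w$ lies in every
$\widehat{T}_s S$, and $S$ is a nonsingular cone.

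\begin{corollary}\label{c.conormal}
Let $S \subset \BP(V \oplus V^{\vee})$ be a nonlinear projective Legendrian manifold which is
stable under $(v,\eta) \mapsto (tv, t^{-1}\eta)$ for all $t \in \C^*$. Then $\widehat{S}$ is the
closure of the conormal bundle of $\widehat{Z} \setminus \{0\} \subset V$, where $Z$ is a quadric
or one of the varieties {\rm (ii)--(iv)} of Theorem \ref{t.dual}. All these cases occur.
\end{corollary}

\begin{proof}
The Lagrangian variety $\widehat{S} \subset T^{\vee} V$ is irreducible and is stable under the
scalings of $V$ and of $V^{\vee}$ separately. So it is the conormal variety of the cone over
$Z := S \cap \BP V$, and $S \cap \BP V^{\vee} = Z^{\vee}$. As $S$ is linearly nondegenerate, $Z$
spans $\BP V$ and is different from it. The varieties $Z$ and $Z^{\vee}$ are the components of the
fixed locus of a $\C^*$-action on the manifold $S$, so they are nonsingular. Now apply Theorem
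\ref{t.dual}.

Conversely, if $Z$ and $Z^{\vee}$ are nonsingular, then $\widehat{S} \setminus \{0\}$ is covered by
two nonsingular open subsets, the conormal bundles of $\widehat{Z} \setminus \{0\}$ and of
$\widehat{Z^{\vee}} \setminus \{0\}$.
\end{proof}

\section{From equisingular Legendrian submanifolds to subadjoint varieties}\label{s.Legendrian}

\begin{definition}\label{d.Legendrian}
Let $(W, \omega)$ be a symplectic vector space of dimension $2m+2$, and let $S \subset \BP W$ be a
nonlinear projective Legendrian manifold.
\begin{itemize}
\item[(i)] Identify $W$ with $W^{\vee}$ by $\omega$. We say that $S$ is {\em equisingular} if the
pair $(S,S)$ is equisingular. Its incidence divisor is
$\{ (s,s') \mid \omega(\widehat{s}, \widehat{s'}) = 0 \}$. By symmetry, it suffices that this
divisor be equisingular over one factor.
\item[(ii)] The {\em subadjoint varieties} are the twisted cubic, the Segre products of $\BP^1$
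with a nonsingular quadric of positive dimension, and the Lagrangian Grassmannian ${\rm LG}(3,6)$,
the Grassmannian $\Gr(3,6)$, the spinor variety $\BS_6$ and the Freudenthal variety $E_7/P_7$ in
their minimal embeddings.
\end{itemize}
\end{definition}

The second result of Section \ref{s.intro} reads as follows.

\begin{theorem}\label{t.Legendrian}
A nonlinear projective Legendrian manifold is equisingular if and only if it is a subadjoint
variety.
\end{theorem}

For the proof, we describe $S$ by generating functions, as in \cite{LM}.

\begin{notation}\label{n.Darboux}
In Definition \ref{d.Legendrian}, fix $y \in S$. Choose linear coordinates $(x_0, x, \xi, \xi_0)$
on $W$, with $x, \xi \in \C^m$, such that
$$\omega = \rd x_0 \wedge \rd \xi_0 + \sum_{i=1}^m \rd x_i \wedge \rd \xi_i, \qquad
y = [0:0:0:1], \qquad \widehat{T}_y S = \{ x_0 = 0, \ x = 0 \}.$$
The Legendrian condition says that
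\begin{equation}\label{e.contact}
x_0 \, \rd \xi_0 - \xi_0 \, \rd x_0 + x \cdot \rd \xi - \xi \cdot \rd x = 0 \quad
\mbox{ on } \widehat{S}.
\end{equation}
In the chart $\xi_0 = 1$, we may use $w = \xi$ as a coordinate on $S$ near $y$. By
(\ref{e.contact}), the function $\phi := (x_0 + x \cdot w)/2$ satisfies
$\rd \phi = x \cdot \rd w$. So $S$ is parametrized near $y$ by
\begin{equation}\label{e.local}
\sigma(w) = (2\phi - w \cdot \nabla \phi, \ \nabla \phi, \ w, \ 1).
\end{equation}
Since $x_0$ and $x$ vanish to second order at $y$, we have $\phi = F + O(\|w\|^4)$ for a cubic form
$F$. It represents the third fundamental form of $S$ at $y$.
\end{notation}

\begin{lemma}\label{l.Hess}
In Notation \ref{n.Darboux}, if $S$ is equisingular and $y$ is general, then the Hessian
determinant of $F$ is not identically zero.
\end{lemma}

\begin{proof}
As $\widehat{T}_y S$ is Lagrangian, $\Psi_y$ is the projection with center $\BP \widehat{T}_y S$.
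It is an isomorphism by Theorem \ref{t.affine}. So $\widehat{T}_s S + \widehat{T}_y S = W$ for
$s \in S \setminus y^{\perp}$. By Terracini's lemma, the secant variety of $S$ is $\BP W$, of
dimension $2m+1$. By \cite{FuH}, the tangent variety of a projective manifold of dimension $m$
either has dimension $2m$ or coincides with the secant variety. Its dimension is at most $2m$, so
it is exactly $2m$ in our case.

The cone over the tangent variety is swept out by the map
$$(w, u_0, u) \mapsto u_0 \, \sigma(w) + (\partial_u \sigma)(w), \qquad
u_0 \in \C, \ u \in \C^m .$$
By (\ref{e.local}), its differential at $(0,u_0,u)$ has rank $m + 1 + {\rm rank}(\Hess \, F(u))$.
For general $y$, $u_0$ and $u$, this rank is $2m+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Legendrian}]
Subadjoint varieties are equisingular by Example \ref{e.flag}. Conversely, let $S$ be equisingular,
and use Notation \ref{n.Darboux} at a general point $y \in S$. Then $y^{\perp} = \{x_0 = 0\}$. In
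the chart $x_0 = 1$, the projection $\Psi_y$ is the map given by $x$. By Theorem \ref{t.affine},
the coordinates $\xi$ and $\xi_0$ are polynomials in $x$ on $S \setminus y^{\perp}$. By
(\ref{e.contact}), the polynomial $f := (\xi_0 + x \cdot \xi)/2$ satisfies
$\rd f = \xi \cdot \rd x$. Thus
$$\Phi_y(x) = (1, \ x, \ \nabla f, \ 2f - x \cdot \nabla f).$$

We claim that $\deg f \leq 3$. Take a general $w \in \C^m$, so that $F(w) \neq 0$. The first
coordinate of $\sigma(tw)$ is $-t^3 F(w) + O(t^4)$. Dividing $\sigma(tw)$ by it, we obtain a curve
in the chart $x_0 = 1$ along which
$$x = - t^{-1} \left( \frac{\nabla F(w)}{F(w)} + O(t) \right), \qquad
\nabla f(x) = \xi = O(t^{-2}) \qquad \mbox{ as } t \to 0.$$
By Lemma \ref{l.Hess}, the map $\nabla F: \C^m \to \C^m$ is dominant. So the homogeneous part of
top degree of $\nabla f$ does not vanish at $\nabla F(w)$. It follows that $\nabla f$ has degree at
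most two, as claimed.

The space $P_y$ is spanned by $1$, the $x_i$, the $\partial_i f$ and $2f - x \cdot \nabla f$. Since
$\deg f \leq 3$, the polynomials $\partial_j \partial_i f$ have degree at most one. By Euler's
formula,
$$\partial_j (2f - x \cdot \nabla f) = \partial_j f - x \cdot \nabla \partial_j f
\equiv - \partial_j f$$
modulo polynomials of degree at most one. Hence $P_y$ is stable under differentiation, and so under
translations. The general points of $S$ span $\BP W$. By Proposition \ref{p.homogeneous}, the
manifold $S$ is the closed orbit in an irreducible representation of a semisimple group. Its ideal
is then generated by quadrics, by Kostant's theorem. The main theorem of \cite{Bu06} states that a
nonsingular irreducible linearly nondegenerate Legendrian variety whose ideal is generated by
quadrics is a subadjoint variety. This completes the proof.
\end{proof}

In the correspondence of \cite{HL}, an equisingular projective VMRT therefore yields only the
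symbol algebras that come from adjoint varieties. The classification of all projective Legendrian
manifolds, like Hartshorne's conjecture itself, is not addressed by our method.

\end{document}
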